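# The monodromy of symmetric zero loci: an equivariant Beauville theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a finite group $G$ act on a smooth projective variety, and consider the smooth zero loci of the invariant sections of a sufficiently positive $G$-vector bundle. Their monodromy commutes with $G$ and fixes the classes coming from fixed loci. We prove that in every positive dimension these are the only constraints, up to finite index. In particular the monodromy group is arithmetic. This covers $G$-invariant hypersurfaces of every degree $d\ge 10|G|-1$. In dimension zero, the Galois group of the enumerative problem is the expected product of wreath products, up to an abelian quotient. We compute this quotient when the bundle descends to the quotient variety.

## 1. Introduction

Monodromy along the $G$-symmetric instances of a geometric problem commutes with $G$. Landi [Lan] expects this to be the only constraint in many situations, which would give a general formula for symmetric monodromy. Brazelton, Landi and Raman [BLR] likewise call the centralizer of $G$ the expected answer, and they find that it fails in a handful of cases. We prove a corrected form of this expectation for every finite group and in every dimension, under an explicit positivity hypothesis.

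### Previous results

For $G=1$, the classical results are Harris's computations of Galois groups [Har] and Beauville's theorem that the monodromy of all smooth hypersurfaces of a given degree is arithmetic [Bea].

With symmetry, computations have mostly been made one group at a time [BR, Lan, PT]. The most complete is [BLR], which treats all automorphism groups of cubic surfaces and plane quartics. For finite subgroups of a torus, Esterov and Lang [EL] obtained wreath products for a large class of sparse systems, as well as counterexamples.

In positive dimension, Zariski closures are known in considerable generality [CT, Kat], but these do not distinguish arithmetic groups from thin ones. Arithmeticity is known for various covers of curves, using the full braid or mapping class group [Lo2, Ve3, GLLM]. It is also known for special families uniformized by period maps, as in [ACT]. I know of no earlier arithmeticity theorem for invariant hypersurfaces with an arbitrary finite group.

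### Setting

Let $Y$ be a smooth connected complex projective variety with a faithful action of a finite group $G$. Let $E$ be a $G$-equivariant vector bundle of rank $r\geq1$, and put $n=\dim Y-r\ge0$. Let $V=H^0(Y,E)^G$, and let $U\subset V$ be the open set of sections transverse to the zero section. **We assume throughout that $U\neq\emptyset$.**

Write $X_s$ for the zero scheme of $s$, and $X$ for the zero scheme of a base point of $U$. Put
$$H=H^n(X,\mathbb Q),\qquad H_{\mathbb Z}=H^n(X,\mathbb Z)/\text{torsion}.$$
The *monodromy group* $\Gamma$ is the image of $\pi_1(U)$ in $\operatorname{GL}(H_{\mathbb Z})$.

A *fixed component* is a connected component $C$ of $Y^K$ for some subgroup $K\subset G$. In particular $Y$ itself is one. Each $X\cap C$ is smooth. Let $F\subset H$ be spanned by the degree $n$ parts of the images of
$$H^*(C,\mathbb Q)\xrightarrow{\text{restriction}}H^*(X\cap C,\mathbb Q)\xrightarrow{\text{Gysin}}H^*(X,\mathbb Q),$$
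as $C$ ranges over all fixed components. These classes are defined over all of $U$. Hence $\Gamma$ is contained in the *expected group*
$$\Gamma^{\exp}=\{\text{isometries of }H_{\mathbb Z}\text{ that commute with }G\text{ and fix }F\text{ pointwise}\}.$$

Let $\pi:Y\to Z=Y/G$ be the quotient and let $\mathcal E=(\pi_*E)^G$. Our positivity hypothesis is that $\mathcal E$ is 9-jet ample:

> **(J)** For distinct points $z_i\in Z$ and integers $k_i\ge1$ with $\sum k_i\le10$, the map $V\to\bigoplus_i\mathcal E/\mathfrak m_{z_i}^{k_i}\mathcal E$ is onto.

**Proposition 1.** *Condition* (J) *holds in each of the following cases.*

(a) *As a vector bundle, $E=E_0\otimes\mathcal L^d$ with $E_0$ globally generated, $\mathcal L$ very ample and $d\ge10|G|-1$.*

(b) *$E=\pi^*(E_0\otimes\mathcal L^d)$, where $E_0$ is a globally generated vector bundle on $Z$, $\mathcal L$ is very ample on $Z$, and $d\ge9$.*

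(c) *$Y$ is a projective space, $E=\mathcal O(d)$, and $V$ is the space of degree $d$ invariants of a finite linear group with projective image $G$. Here the ring of invariants is generated in degrees $\le\beta$, and $d\ge10\beta^2$.*

### Main results

**Theorem A.** *Assume* (J) *and $n\ge1$. Then $\Gamma$ has finite index in $\Gamma^{\exp}$. More precisely, $H=F\oplus M$ with $M=F^\perp$, and $\Gamma$ has finite index in the group of all $G$-equivariant isometries of the lattice $M\cap H_{\mathbb Z}$.*

To state the enumerative result, let $G_C$ be the pointwise stabilizer of a fixed component $C$. Put
$$C^\circ=\{x\in C:G_x=G_C\},\qquad W_C=\operatorname{Stab}_G(C)/G_C.$$
The sets $C^\circ$ partition $Y$, and $W_C$ acts freely on $C^\circ$. In particular $Y^\circ$ is the locus where $G$ acts freely.

If $n=0$, let $m_C$ be the number of $W_C$-orbits in $X\cap C^\circ$. In this case $\Gamma^{\exp}$ consists of the permutations of $X$ that commute with $G$ and preserve every $X\cap C$. Thus
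$$\Gamma^{\exp}=\prod_C W_C\wr S_{m_C},$$
where $C$ runs over the fixed components with $m_C>0$, modulo $G$. Let $\Pi:\Gamma^{\exp}\to\prod_C W_C^{\rm ab}$ be given on each factor by $(w_1,\dots,w_m;\sigma)\mapsto w_1\cdots w_m$.

**Theorem B.** *Assume* (J) *and $n=0$.*

(i) *The Galois group $\Gamma$ contains $\ker\Pi$.*

(ii) *Suppose each stabilizer $G_x$ acts trivially on $E_x$. Let $G_{\rm ref}\subset G$ be generated by the elements that fix a divisor pointwise. Then $\Gamma^{\exp}=G\wr S_m$ with $m=|X|/|G|$, and*
$$\Gamma=\{(g_1,\dots,g_m;\sigma):\ g_1\cdots g_m\in G_{\rm ref}\,[G,G]\}.$$
*So $\Gamma$ is the full centralizer of $G$ in the symmetric group of $X$ if and only if $G/G_{\rm ref}$ is perfect.*

**Corollary C (symmetric hypersurfaces).** *Let $n\geq 1$, and let a finite group $G\subset\operatorname{PGL}_{n+2}(\mathbb C)$ preserve a smooth hypersurface $X$ of degree $d$. Linearize $\mathcal O(d)$ so that the equation of $X$ is invariant. Suppose that $d\ge10|G|-1$, or that Proposition 1(c) applies. Then $\Gamma$ is arithmetic.*

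*It has finite index in the centralizer of $G$ in the monodromy group of all smooth degree $d$ hypersurfaces if and only if $X$ contains no fixed component of dimension $n/2$.*

For example, this applies to symmetric polynomials in $n+2$ variables of any degree $d\ge10(n+2)^2$. For $n=2$ and $d$ odd, the fixed line $x_1+x_2=x_3+x_4=0$ lies on $X$. The centralizer is then too large by an infinite index, so the condition on $F$ is needed.

**Corollary D (a bound independent of the group).** *Let $Y\to Z$ be any finite Galois cover of a normal projective variety of dimension $\ge2$, with $Y$ smooth and connected. Let $\mathcal L$ be very ample on $Z$ and let $d\ge9$. Then the monodromy of the smooth preimages of members of $|\mathcal L^d|$ has finite index in the group of equivariant isometries of their vanishing lattice.*

Some positivity is necessary. For quintic threefolds invariant under the Dwork group $(\mathbb Z/5)^3$, the monodromy on $H^3(X)^G$ has infinite index in an arithmetic subgroup of $\operatorname{Sp}_4$ [BT]. Our results do not cover low-degree cases such as cubic surfaces, and we do not compute the index in Theorem A.

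### Method

Section 4 computes the invariant tensors of order four. This combines Larsen's fourth-moment principle, as used by Katz [Kat], with a stratification of fibre powers in the style of Voisin [Voi].

Section 5 begins, as Beauville does, by degenerating to a large singularity. Its local monodromy acts in the same way near every point of a $G$-orbit, so it does not see the group ring. The key step is to split the singularity in two and carry one half along a path from $p$ to $gp$. This produces unipotent elements with arbitrary coefficients in $\mathbb Q[G]$.

Section 6 deduces arithmeticity by an argument in the spirit of Venkataramana [Ve1].

## 2. Results used

We use standard mixed Hodge theory and standard facts on isolated singularities [AGV, Lo1], together with the following three theorems.

**(D)** (Deligne [Del, 4.1.1, 4.2.6].) Let $\mathcal X\to U$ be smooth and projective, with $U$ smooth and connected. The monodromy representation on the rational cohomology of a fibre is semisimple. Its invariants are the restrictions of classes on a smooth compactification of $\mathcal X$.

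**(EJ)** (Ebeling [Ebe] in even dimension, Janssen [Jan] in odd dimension.) Let $f$ be a quasi-homogeneous isolated hypersurface singularity with nondegenerate Milnor lattice. Then the monodromy group $\Gamma_f$ of its miniversal deformation has finite index in the isometry group of that lattice.

**(RV)** (Raghunathan [Rag], Venkataramana [Ve2]; see [Ve3] for the formulation with arbitrary parabolics.) Let $\mathbf S$ be a connected semisimple $\mathbb Q$-group whose $\mathbb Q$-simple factors all have $\mathbb Q$-rank $\ge2$. Let $\mathbf N^\pm$ be the unipotent radicals of opposite parabolic $\mathbb Q$-subgroups that contain no such factor. If a subgroup of $\mathbf S(\mathbb Z)$ contains finite-index subgroups of both $\mathbf N^+(\mathbb Z)$ and $\mathbf N^-(\mathbb Z)$, then it has finite index.

The last theorem is usually stated for one absolutely almost simple group over a number field. The form above follows by applying it to each factor.

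## 3. Jets and transversality

*Proof of Proposition 1.* Forms of degree $d$ on a projective space surject onto $\bigoplus\mathcal O/\mathfrak m_{x_i}^{k_i}$ whenever $\sum k_i\le d+1$. This property passes to subvarieties, and it survives tensoring with a globally generated bundle. This proves (b).

For (a), linearize the action of $G_x$ at $x$ and put $z=\pi(x)$. Every linear form $\ell$ satisfies $\prod_{h\in G_x}(\ell-h\ell)=0$, so $\ell^{|G_x|}\in\mathfrak m_z\mathcal O_{Y,x}$. Such powers span the forms of degree $|G_x|$, hence $\mathfrak m_x^{|G_x|}\subset\mathfrak m_z\mathcal O_{Y,x}$. Since $\sum_{x\in\pi^{-1}(z)}|G_x|=|G|$, the space $H^0(Y,E)$ surjects onto $\bigoplus E/\mathfrak m_{z_i}^{k_i}E$. Now take invariants.

For (c), let $A$ be the invariant ring, so that $Z=\operatorname{Proj}A$. Fix homogeneous generators of degree $\le\beta$, and let $a$ be one of degree $e$. On the chart $a\neq0$, the sheaf $\mathcal E_d=(\pi_*\mathcal O(d))^G$ corresponds to $A[a^{-1}]_d$.

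Any $e$ integers have a nonempty subsum divisible by $e$. Hence the algebra $A[a^{-1}]_0$ and the module $A[a^{-1}]_d$ are both generated by elements $\mu a^j$, where $j\in\mathbb Z$ and $\mu$ is a product of at most $e$ generators. Since $\deg\mu\le\beta^2$, it follows that $A_d\to\mathcal E_d/\mathfrak m_z^k\mathcal E_d$ is onto for $d\ge k\beta^2$.

Given $z\ne z'$, there is a homogeneous $b\in A$ of degree $\le\beta^2$ that is nonzero at $z$ and lies in $\mathfrak m_{z'}\mathcal E_{\deg b}$. To find it, choose generators $a,a'$ that are nonzero at $z,z'$ respectively. If $a(z')=0$, take $b=a^{\deg a'}$. Otherwise take $b=\mu-ca^j$, where $\mu/a^j$ is an algebra generator separating $z$ from $z'$ and $c$ is its value at $z'$.

Choose such an element $b_i$ for each pair $(z_1,z_i)$, and put $b=\prod_{i\ge2}b_i^{k_i}$. Then $bA_{d-\deg b}$ surjects onto the first summand in (J) and maps to zero in the others. The same argument applies to every summand. ∎

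From now on we assume (J). Put $J^k_x=(E/\mathfrak m_x^{k+1}E)^{G_x}$. This is a quotient of $\mathcal E/\mathfrak m_{\pi(x)}^{k+1}\mathcal E$. So for points $x_i$ in distinct orbits,
$$V\to\bigoplus_iJ^{k_i}_{x_i}\ \text{ is onto whenever }\ \sum(k_i+1)\le10.\tag{1}$$

For a fixed component $C$, let $r_C$ be the rank of $E_C=(E|_C)^{G_C}$. An invariant section restricts to a section of $E_C$. If $s\in U$ vanishes at $x\in C$, then $d_xs:T_xY\to E_x$ is equivariant and onto, so it is onto on $G_C$-invariants. Therefore
$$\mathcal X_C=\{(x,s)\in C\times U:s(x)=0\}$$
is either empty, or smooth and projective over $U$ of relative dimension $\dim C-r_C$.

**Lemma 2.** *Let $\mathcal S=\{(x,s)\in Y\times V:\ s(x)=0,\ d_xs\text{ is not onto}\}$.*

(i) *$\dim\mathcal S<\dim V$.*

(ii) *Prescribe jets in $J^{k_i}_{p_i}$ at points $p_i$ in distinct orbits, with $\sum(k_i+1)\le8$. A general $s\in V$ with these jets is transverse away from the orbits $Gp_i$.*

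(iii) *If $n\ge1$ and $C\ne Y$, then $\dim(X\cap C)<n$.*

*Proof.* (i) Suppose an irreducible component $\mathcal S_0$ has dimension $\ge\dim V$. Its image $D\subset V$ is a proper closed subvariety, because $U\ne\emptyset$. Over a general point $s\in D$, which is a smooth point, the fibre has positive dimension. So there are points $(x,s),(x',s)\in\mathcal S_0$ that lie on no other component of $\mathcal S$ and satisfy $Gx\ne Gx'$.

Put $K_x=\ker(V\to J_x^1)$. The irreducible set $\{x\}\times(s+K_x)$ lies in $\mathcal S$, hence in $\mathcal S_0$. The same holds for $x'$, so $K_x+K_{x'}\subset T_sD$. But $K_x+K_{x'}=V$ by (1), a contradiction.

(ii) Over a stratum $C^\circ$ the spaces $J_x^1$ form a vector bundle $Q$. The set $\mathcal S\cap(C^\circ\times V)$ is the preimage of a closed set $B\subset Q$ under the surjective bundle map $C^\circ\times V\to Q$. By (i), $\dim B<\operatorname{rk}Q$.

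Let $V'$ be the affine space of sections with the prescribed jets. By (1), the map $(C^\circ\setminus\bigcup Gp_i)\times V'\to Q$ has fibres of dimension $\dim V'-\operatorname{rk}Q$. So the preimage of $B$ has dimension less than $\dim V'$ and does not dominate $V'$.

(iii) Otherwise $\dim C-r_C=n$. Then for $x\in C$, the spaces $T_xY/T_xC$ and $E_x/E_{C,x}$ have the same positive dimension. Consider the sections $s$ for which $s(x)=0$ and $d_xs$ induces a singular map between these two spaces. They form a nonempty cone of codimension at most $r_C+1$, and each satisfies $(x,s)\in\mathcal S$. Thus $\dim\mathcal S\ge\dim V+n-1$, contradicting (i). ∎

## 4. Invariant tensors

Fix $m\le4$. Stratify $Y^m$ by recording which equations $x_i=gx_j$ hold, for $1\le i,j\le m$ and $g\in G$, and then taking connected components. The closure $\bar S$ of a stratum $S$ is a union of strata. It is the image of a closed embedding
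$$\iota:C_1\times\dots\times C_l\to Y^m,\qquad (y_1,\dots,y_l)\mapsto(g_iy_{b(i)})_{i=1}^m,\tag{2}$$
for some fixed components $C_j$, elements $g_i\in G$ and surjection $b:\{1,\dots,m\}\to\{1,\dots,l\}$. The stratum $S$ is the open part where $y_j\in C_j^\circ$ and the $y_j$ lie in distinct orbits.

**Lemma 3.** *The $\pi_1(U)$-invariants in $H^*(X^m,\mathbb Q)$ are spanned by the classes*
$$\iota_*\big(\alpha_1|_{X\cap C_1}\times\dots\times\alpha_l|_{X\cap C_l}\big),\qquad\alpha_j\in H^*(C_j,\mathbb Q),$$
*with $\iota$ as in* (2).

*Proof.* The Borel–Moore homology $H_i^{BM}(T,\mathbb Q)$ of a variety $T$ has weights $\ge-i$. Put $P(T)=\bigoplus_iW_{-i}H_i^{BM}(T,\mathbb Q)$. For $T'\subset T$ closed, the long exact sequence gives an exact sequence
$$P(T')\to P(T)\to P(T\setminus T')\to0.\tag{3}$$
For smooth $T$, Poincaré duality identifies $P(T)$ with the image of the cohomology of a smooth compactification.

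Let $\mathcal T=\{(x_1,\dots,x_m,s)\in Y^m\times U:s(x_i)=0\text{ for all }i\}$. Let $\mathcal T_S$ and $\mathcal T_{\bar S}$ be its parts over $S$ and $\bar S$. By (1), $\mathcal T_S$ is an open subset of a vector bundle over $S$. By (3) and homotopy invariance, $P(\mathcal T_S)$ is therefore spanned by pullbacks of classes in $H^*(\bar S)=\bigotimes_jH^*(C_j)$.

These pullbacks extend to
$$\mathcal T_{\bar S}\cong\mathcal X_{C_1}\times_U\dots\times_U\mathcal X_{C_l},$$
which is smooth and projective over $U$. Add the strata in order of increasing dimension and apply (3) at each step. This shows that $P(\mathcal T)$ is spanned by the push-forwards of the extended classes.

By (D), $P(\mathcal T)$ surjects onto the invariants. Push-forward commutes with restriction to a fibre, since $\mathcal T_{\bar S}$ and $\mathcal T$ are both smooth and projective over $U$. ∎

The case $m=1$ gives $H^\Gamma=F$. By semisimplicity, $H=F\oplus M$, where $M$ is the sum of the nontrivial irreducible $\Gamma$-submodules. The two summands are orthogonal. Hence $M=F^\perp$, and it is nondegenerate and $G$-stable.

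Let $\mathbf O$ be the $\mathbb Q$-group of $G$-equivariant isometries of $M$, and let $\mathbf O(\mathbb Z)$ be the stabilizer of $M\cap H_{\mathbb Z}$. Restriction to $M$ gives inclusions
$$\Gamma\subset\Gamma^{\exp}\subset\mathbf O(\mathbb Z).$$

**Proposition 4.** *If $n\ge1$, the Lie algebra $\mathfrak g$ of the Zariski closure of $\Gamma$ is an ideal of $\operatorname{Lie}\mathbf O$.*

*Proof.* We first show that every $\Gamma$-invariant in $M^{\otimes4}$ is $\mathbf O$-invariant. These invariants are spanned by the projections of the classes in Lemma 3. Each such class is a product of one factor for each block $b^{-1}(j)$.

For a block of size $k$, view the factor as a homology class on $X^k$. Its degree is at most $2\dim(X\cap C_j)\le2n$. Only its part of degree $kn$ can project nontrivially to $M^{\otimes k}$. There are three cases.

- If $k=1$, that part lies in $F$, so its projection is zero.
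- If $k\ge3$, that part is zero, because $kn>2n$.
- If $k=2$, that part is zero unless $C_j=Y$, by Lemma 2(iii). In that case it is a multiple of the graph of some $g\in G$. Its projection is the tensor corresponding to $g|_M$, which is $\mathbf O$-invariant.

This proves the claim about invariants.

By (D) the Zariski closure of $\Gamma$ is reductive. So $\mathfrak g$ is the image of a $\Gamma$-equivariant projector in $\operatorname{End}(\operatorname{End}M)\cong M^{\otimes4}$. This projector is $\mathbf O$-equivariant, hence $\mathfrak g$ is stable under $\mathbf O$. ∎

## 5. Unipotent elements

In Sections 5 and 6 we assume $n\ge1$ and put $\varepsilon=(-1)^n$. We identify $H_n(X,\mathbb Q)$ with $H$. For $a,b\in M$, define $\tau(a,b)\in\operatorname{Lie}\mathbf O$ by
$$\tau(a,b)x=\sum_{h\in G}\big[(x,ha)\,hb-\varepsilon\,(x,hb)\,ha\big].$$
Then $\tau(ha,hb)=\tau(a,b)$ for $h\in G$, and $\gamma\tau(a,b)\gamma^{-1}=\tau(\gamma a,\gamma b)$ for $\gamma\in\mathbf O$. For subspaces $A,B$, write $\tau(A,B)$ for the span of the $\tau(a,b)$ with $a\in A$ and $b\in B$.

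If $I$ is a totally isotropic $G$-submodule, the product of any two elements of $\tau(I,I)$ is zero. So $1+\tau(I,I)$ is a vector group.

**Proposition 5.** *There is a totally isotropic submodule $I\subset M$, free of rank $4$ over $\mathbb Q[G]$, such that $\Gamma$ contains a lattice in $1+\tau(I,I)$.*

*Proof.* **Step 1: two singularities.** In $n+1$ variables, put $f=x^7+q$ and $f_1=x^3+q$, where
$$q=\begin{cases}y^3+w_1^2+\dots+w_{n-1}^2&n\text{ odd},\\ y^3+z^3+w_1^2+\dots+w_{n-2}^2&n\text{ even}.\end{cases}$$

The classical monodromy of $\sum x_i^{a_i}$ is semisimple. Its eigenvalues are the products $\prod\zeta_i$ with $\zeta_i^{a_i}=1\ne\zeta_i$, and its fixed space is the radical of the intersection form. The number of squares in $q$ is even. Therefore the Milnor lattice of $f$ is nondegenerate, and that of $f_1$ has a radical of rank $2$.

The Jacobian ideals satisfy $\mathfrak m^8\subset\mathfrak m^2\operatorname{Jac}(f)$ and $\mathfrak m^4\subset\mathfrak m^2\operatorname{Jac}(f_1)$. So $f$ is 7-determined and $f_1$ is 3-determined.

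**Step 2: one large singular orbit.** Choose $p\in Y^\circ$ and a trivialization of $E$ near $p$. Choose local coordinates at $p$ consisting of the variables of $f$ and further variables $t_1,\dots,t_{r-1}$. By Lemma 2(ii), some $s_0\in V$ has the 7-jet of $(f,t_1,\dots,t_{r-1})$ at $p$ and is transverse away from $Gp$.

By determinacy, $(X_{s_0},p)\cong\{f=0\}$. The space $T^1$ of first-order deformations of this germ is a quotient of $E/\mathfrak m_p^8E$. So by (1), a neighbourhood $B$ of $s_0$ maps submersively to the base of the miniversal deformation. We take $B$ to be the product of that base with a ball. Then $B\cap U$ is the preimage of the complement of the discriminant.

Take the base point in $B\cap U$. The variety $X$ contains a Milnor fibre $\Phi$ of $f$, and the translates $g\Phi$ are pairwise disjoint. Put $\Lambda=H_n(\Phi,\mathbb Q)$. Since $\Lambda$ is nondegenerate, the orthogonal sum $\bigoplus_gg\Lambda=\mathbb Q[G]\otimes\Lambda$ embeds in $H$.

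By the Picard–Lefschetz formula, $\pi_1(B\cap U)$ acts on this summand through the full group $1\otimes\Gamma_f$, and it acts trivially on the orthogonal complement. In this way we regard $\Gamma_f$ as a subgroup of $\Gamma$. The classical monodromy $T\in\Gamma_f$ satisfies $(T-1)\Lambda=\Lambda$, so $\mathbb Q[G]\otimes\Lambda\subset M$.

**Step 3: splitting the singularity.** For $\lambda\ne0$, the deformation
$$x^3(x-\lambda)^3(x-2\lambda)+q=0$$
has exactly two singular points, both of type $f_1$. By versality, some $s_1\in B$ has exactly two singular orbits $Gp_1$ and $Gp_2$, where $p_1,p_2$ are near $p$ and of type $f_1$.

Move the base point close to $s_1$. The Milnor fibres $\Phi_1,\Phi_2$ of $p_1,p_2$ are disjoint subsets of $\Phi$. Their vanishing cycles form part of a distinguished basis, so $H_n(\Phi_1)\oplus H_n(\Phi_2)\to H_n(\Phi)$ is injective.

Let $R_i\subset\Lambda$ be the radical of $H_n(\Phi_i,\mathbb Q)$. Then $I_0=R_1\oplus R_2$ is totally isotropic of dimension $4$. Put $I=\mathbb Q[G]\otimes I_0\subset M$.

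**Step 4: moving one singular point.** We claim that for each $g\in G$ there is $\psi_g\in\Gamma$ with
$$\psi_gR_1=R_1,\qquad\psi_gR_2=gR_2.\tag{4}$$

Let $\mathcal K\to Y^\circ$ be the bundle of 3-jets of sections whose zero scheme has a singularity of type $f_1$. Each fibre is a single orbit of the connected group of 3-jets of contact equivalences, so $\mathcal K$ is irreducible.

Let $\Sigma$ be the variety of triples $(x_1,x_2,s)$ such that $x_1,x_2\in Y^\circ$ lie in distinct orbits, $s\in V$, and $j^3_{x_i}s\in\mathcal K$ for $i=1,2$. By (1), $\Sigma$ is an affine bundle over an open subset of $\mathcal K\times\mathcal K$. So it is irreducible.

Let $\Sigma'\subset\Sigma$ be the constructible subset where $s$ is transverse away from $Gx_1\cup Gx_2$. It is open in the classical topology. Indeed, the sum of the Milnor numbers near a singular point is upper semicontinuous, so no further singularity can split off from $x_i$. Thus $\Sigma'$ is Zariski open, and hence connected.

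Let $\sigma=(x_1,x_2,s)\in\Sigma'$, and let $B_\sigma\subset V$ be a small ball around $s$. The radicals of the Milnor fibres at $x_1$ and $x_2$ define two local subsystems $R_1(\sigma),R_2(\sigma)$ of the homology local system over the connected set $B_\sigma\cap U$.

For $\sigma'$ close to $\sigma$, each Milnor fibre of $\sigma'$ is contained in the corresponding Milnor fibre of $\sigma$. The inclusion is injective on $H_n$, as in Step 3, and the ranks are equal. So $R_i(\sigma')=R_i(\sigma)$ near the section underlying $\sigma'$.

Call two points of $\Sigma'$ equivalent if parallel transport along some path in $U$ carries one ordered pair of subspaces to the other. We have shown that the equivalence classes are open, so there is only one. The points $(p_1,p_2,s_1)$ and $(p_1,gp_2,s_1)$ give the pairs $(R_1,R_2)$ and $(R_1,gR_2)$. This proves (4).

**Step 5: generating $\tau(I,I)$.** Let $\mathfrak a$ be the $\mathbb Q$-span of the additive group $\{\xi\in\tau(I,I):1+\xi\in\Gamma\}$. We must show that $\mathfrak a=\tau(I,I)$. Note that $\mathfrak a$ is stable under conjugation by elements of $\Gamma$ that preserve $I$.

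Choose nonzero $a\in R_1$ and $b\in R_2$. By (EJ), a positive power of the unipotent isometry
$$x\mapsto x+(x,a)b-\varepsilon(x,b)a$$
of $\Lambda$ lies in $\Gamma_f$. It acts on $M$ as the same power of $1+\tau(a,b)$. So $\tau(a,b)\in\mathfrak a$.

Fix $g\in G$. Conjugating by $\psi_g$ gives $\tau(a',gb')\in\mathfrak a$ for some nonzero $a'\in R_1$ and $b'\in R_2$.

Let $T_g\subset I_0\otimes I_0$ be the preimage of $\mathfrak a$ under $u\otimes v\mapsto\tau(u,gv)$. It is stable under the stabilizer of $I_0$ in $\Gamma_f$. A choice of isotropic subspace of $\Lambda$ dual to $I_0$ embeds $\operatorname{SL}(I_0)$ in the isometry group of $\Lambda$. By (EJ), $\Gamma_f$ meets this copy of $\operatorname{SL}_4$ in an arithmetic subgroup, which is Zariski dense. So $T_g$ is $\operatorname{SL}(I_0)$-stable.

The representations $\operatorname{Sym}^2I_0$ and $\bigwedge^2I_0$ are irreducible and non-isomorphic. The element $a'\otimes b'\in T_g$ has a nonzero component in each, because $a'$ and $b'$ are independent. Hence $T_g=I_0\otimes I_0$.

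Finally, $\tau(I,I)=\sum_g\tau(I_0,gI_0)$, so $\mathfrak a=\tau(I,I)$. ∎

## 6. Proof of Theorem A

**The groups.** For an irreducible complex representation $\rho$ of $G$, put $M_\rho=\operatorname{Hom}_G(\rho,M_{\mathbb C})$. Then $\mathbf O_{\mathbb C}$ is a product of

- one group $\operatorname{O}(M_\rho)$ or $\operatorname{Sp}(M_\rho)$ for each self-dual $\rho$, and
- one group $\operatorname{GL}(M_\rho)$ for each pair $\{\rho,\rho^*\}$ with $\rho\not\cong\rho^*$.

Let $\mathbf S\subset\mathbf O$ be the common kernel of the determinants on the spaces $M_\rho$. It is a connected $\mathbb Q$-group. For a nondegenerate submodule $M'\subset M$, define $\mathbf S(M')\subset\mathbf S$ in the same way, acting trivially on $M'^\perp$.

The group $\mathbf S(\mathbb Z)$ has finite index in $\mathbf O(\mathbb Z)$. To see this, let $\gamma\in\mathbf O(\mathbb Z)$. Its determinant on the $\rho$-isotypic part of $M_{\mathbb C}$ is an algebraic integer in $\mathbb Q(e^{2\pi i/|G|})$. All conjugates of this number have absolute value $1$, because $\gamma$ preserves the nondegenerate form $(x,\bar y)$ on every isotypic part. So it is one of finitely many roots of unity, and the same follows for $\det(\gamma|M_\rho)$.

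Let $u_1,\dots,u_4$ be a $\mathbb Q[G]$-basis of the module $I$ of Proposition 5. By Witt decomposition there is a totally isotropic free submodule $I'$ with a basis $v_1,\dots,v_4$ such that
$$(v_i,hu_j)=\delta_{ij}\,\delta_{h,1}.$$
In particular $\dim M_\rho\ge8$ for every $\rho$. So $\mathbf S$ is semisimple, with one almost simple complex factor for each group listed above.

The split torus acting by $u_i\mapsto t_iu_i$ and $v_i\mapsto t_i^{-1}v_i$ maps with finite kernel to every factor. Hence every $\mathbb Q$-simple factor of $\mathbf S$ has $\mathbb Q$-rank at least $4$. The same is true of $\mathbf S(I\oplus I'')$ for any totally isotropic submodule $I''$ that pairs perfectly with $I$.

For a nonzero free totally isotropic submodule $L$, the stabilizer of $L$ in $\mathbf S$ is a parabolic subgroup containing no simple factor. Its unipotent radical $\mathbf N(L)$ has Lie algebra $\tau(L,L^\perp)$. This follows from the usual description in the full orthogonal or symplectic group by averaging over $G$. Two such submodules that pair perfectly give opposite parabolics.

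**Zariski density.** By Proposition 5, the ideal $\mathfrak g$ of Proposition 4 contains $\tau(I,I)$. This space is the Lie algebra of the unipotent radical of the stabilizer of $I$ in $\mathbf S(I\oplus I')$. It therefore projects nontrivially to every simple factor. Hence $\mathfrak g\supset\operatorname{Lie}\mathbf S$, and $\Gamma_0=\Gamma\cap\mathbf S$ is Zariski dense in $\mathbf S$.

Put $L=\mathbb Q[G]u_1$. Let $\Omega\subset\mathbf S$ be the open set of $\gamma$ for which both pairings $I\times\gamma I$ and $L\times\gamma L$ are perfect. It contains the element $w$ that sends $u_i\mapsto v_i$ and $v_i\mapsto\varepsilon u_i$, and is the identity on $(I\oplus I')^\perp$. This element has determinant $1$ on each $M_\rho$ because $4$ is even. Hence $\Gamma_0\cap\Omega$ is Zariski dense in $\Omega$.

For $\gamma\in\Omega$, put
$$\Theta_\gamma=L^\perp\cap(I\oplus\gamma I).$$

**Arithmetic subgroups of small rank.** Let $\gamma\in\Gamma_0\cap\Omega$. Then $\Gamma_0$ contains lattices in $1+\tau(I,I)$ and in $1+\tau(\gamma I,\gamma I)$. These are opposite unipotent radicals in $\mathbf S(I\oplus\gamma I)$. By (RV), $\Gamma_0$ contains an arithmetic subgroup of $\mathbf S(I\oplus\gamma I)$.

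For $v\in\Theta_\gamma$, the element $\tau(u_1,v)$ is nilpotent and lies in the Lie algebra of this group. Therefore
$$\exp\big(k\,\tau(u_1,v)\big)\in\Gamma_0\quad\text{for some integer }k\ge1.\tag{5}$$

**The spaces $\Theta_\gamma$ span $L^\perp$.** Let $\Theta$ be the sum of the $\Theta_\gamma$ over $\gamma\in\Gamma_0\cap\Omega$. On $\Omega$, the space $\Theta_\gamma$ has constant dimension $7|G|$ and varies algebraically. So $\Theta_\gamma\subset\Theta$ is a closed condition on $\gamma$. By density it holds for all $\gamma\in\Omega(\mathbb Q)$.

In particular $\Theta\supset\Theta_w$, which contains $I$ and $v_2$.

Let $y\in(I\oplus I')^\perp$ and put $\eta=\exp\tau(u_2,y)$. This element fixes $I$ pointwise, so $\eta w\in\Omega$ and $\Theta_{\eta w}=\eta\Theta_w$. We have $\tau(u_2,y)v_2=y$ and $\tau(u_2,y)y\in I$. Thus
$$\eta v_2\equiv v_2+y\pmod I,$$
and so $y\in\Theta$. Since $L^\perp=\Theta_w\oplus(I\oplus I')^\perp$, we conclude that $\Theta=L^\perp$.

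**Conclusion.** The Lie algebra of $\mathbf N(L)$ is $\tau(L,L^\perp)=\tau(u_1,L^\perp)$. By (5) and the preceding step, $\Gamma_0\cap\mathbf N(L)$ is Zariski dense in $\mathbf N(L)$. A Zariski dense subgroup of the integer points of a unipotent group has finite index.

Conjugating by any $\gamma\in\Gamma_0\cap\Omega$ gives the same statement for the opposite radical $\mathbf N(\gamma L)$. By (RV), $\Gamma_0$ has finite index in $\mathbf S(\mathbb Z)$. Hence $\Gamma$ has finite index in $\mathbf O(\mathbb Z)$, and therefore in $\Gamma^{\exp}$. ∎

## 7. Proof of Theorem B

Now $n=0$, so $\dim Y=r$.

**Part (i).** For $x,x'\in X\cap C^\circ$ in distinct orbits, let $t_{x,x'}$ be the permutation that exchanges $gx$ and $gx'$ for all $g\in G$ and fixes all other points.

If $m_C\ge2$, these permutations generate the kernel of $W_C\wr S_{m_C}\to W_C^{\rm ab}$. Indeed, they generate $S_{m_C}$ and the elements $(w,w^{-1},1,\dots,1)$. These elements and their $S_{m_C}$-conjugates generate the kernel of the product map $W_C^{m_C}\to W_C^{\rm ab}$.

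If $C$ is a point, its factor of $\Gamma^{\exp}$ is trivial. So suppose that $\dim C>0$ and $m_C>0$. It suffices to show that $m_C\ge2$ and that $\Gamma$ contains every $t_{x,x'}$.

Take $p\in X\cap C^\circ$. Transversality gives $T_pY\cong E_p$ as representations of $G_p$. Choose linearizing coordinates $z_1,\dots,z_r$ at $p$, with $z_1$ invariant and the span of the others $G_p$-stable. Trivialize $E$ equivariantly with fibre $T_pY$. Then $(z_1^2,z_2,\dots,z_r)$ is an invariant local section. By Lemma 2(ii), some $s_0\in V$ has this 2-jet at $p$ and is transverse away from $Gp$.

Choose $s'\in V$ with $s'(p)=(-1,0,\dots,0)$. For small $\lambda\ne0$, the section $s_0+\lambda s'$ has exactly two zeros near $p$. They are simple, with $z_1\sim\pm\sqrt\lambda$. The same is true of the restriction to $C$, so both zeros lie in $C^\circ$. They lie in distinct orbits, because $G_p$ fixes each of them. Thus $m_C\ge2$, and a small circle in $\lambda$ has monodromy of the form $t_{x,x'}$.

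Now consider the triples $(x,x',s)$ with $s\in U$ and $x,x'\in X_s\cap C^\circ$ in distinct orbits. They form a covering space of $U$. By (1), this space is open in a vector bundle over an open subset of $C\times C$, so it is connected. Hence $\Gamma$ is transitive on such pairs, and it contains every $t_{x,x'}$.

**Part (ii).** Here $\mathcal E$ is a vector bundle and $E=\pi^*\mathcal E$. For $C\neq Y$ we have $r_C=r>\dim C$. So $X\subset Y^\circ$ and $\Gamma^{\exp}=G\wr S_m$. Also $m>0$, since (1) provides a section with a simple zero.

By part (i), it remains to compute $\Pi(\Gamma)\subset G^{\rm ab}$. The group $\pi_1(U)$ is generated by meridians around the divisorial components $D$ of $V\setminus U$. By Lemma 2(i), a general $s\in D$ has finitely many zeros.

Suppose a zero $x$ of $s$ lies in $Y^\circ$. It has a neighbourhood disjoint from its translates. For a nearby transverse section, take the zeros in this neighbourhood as representatives of their orbits. The meridian permutes these representatives, so they contribute trivially to $\Pi$.

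The sections that vanish somewhere on a stratum $C^\circ\neq Y^\circ$ form the image of
$$\{(x,s)\in C^\circ\times V:s(x)=0\}.$$
This variety is irreducible of dimension $\dim V-\operatorname{codim}C$. So only divisors $C$ can contribute.

Let $C$ be such a divisor. Then $G_C$ is cyclic, and $Z$ is smooth along $\pi(C^\circ)$. Take a general pair $(x,s)$ as above. By (J), $\pi(x)$ is a simple zero of $s$ as a section of $\mathcal E$. Moreover $s$ has no other orbit of zeros outside $Y^\circ$, since by (1) the pairs with a second such orbit form a set of dimension at most $\dim V-2$.

These sections therefore sweep out a divisor in $V\setminus U$. Its meridian moves the simple zero once around the branch divisor $\pi(C)$. So $\Pi$ sends this meridian to the class of a generator of $G_C$.

The groups $G_C$, for divisors $C$, generate $G_{\rm ref}$. Hence $\Pi(\Gamma)$ is the image of $G_{\rm ref}$ in $G^{\rm ab}$. ∎

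## 8. Proofs of the corollaries

If $X$ meets a fixed component $C$ transversally, then the classes that $C$ contributes to $F$ are restrictions of classes on $Y$.

*Proof of Corollary D.* Bertini's theorem gives $U\ne\emptyset$, and Proposition 1(b) gives (J). Stabilizers act trivially on the fibres of $\pi^*\mathcal L^d$, so $X$ meets every fixed component transversally. Hence $F$ is the image of $H^n(Y,\mathbb Q)$, and $M$ is the vanishing cohomology. Now apply Theorem A. ∎

*Proof of Corollary C.* Arithmeticity follows from Proposition 1 and Theorem A.

The fixed components are linear subspaces. Each one is either transverse to $X$ or contained in $X$. In the latter case its dimension is at most $n/2$, because $X$ is smooth. Thus $F=0$ for $n$ odd. For $n$ even, $F$ is spanned by $h^{n/2}$, where $h$ is the hyperplane class, and by the classes of the fixed components of dimension $n/2$ contained in $X$.

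If there are no such components, the centralizer in question lies between $\Gamma$ and $\Gamma^{\exp}$. The index is then finite.

Suppose $C$ is such a component. Its class is not a multiple of $h^{n/2}$, since otherwise $[C]^2=1/d$. So $F$ contains a nonzero primitive class $y$. Choose $y'\in F$ with $(y',y)\ne0$.

The formula for $\tau$ defines a nilpotent endomorphism $\xi=\tau(u_1,y)$ of $H$ with $\xi h^{n/2}=0$ and $\xi y'\ne0$. By Beauville's theorem [Bea], some positive power of $\exp\xi$ lies in the monodromy group of all smooth hypersurfaces, and it commutes with $G$. No positive power of $\exp\xi$ fixes $y'$, so none lies in $\Gamma$. Hence the index is infinite. ∎
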